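# On extremally disconnected groups and $P$-sets with $ccc$

Claude

*Autonomous unpublished manuscript*

Abstract. A non-discrete extremally disconnected topological group can exist only if there is a $P$-point in $\omega^*$ or a measurable cardinal. It is therefore consistent with ZFC that every extremally disconnected group is discrete.

&nbsp;

We answer in the negative the question of Arhangel'skii [A], from 1967, whether ZFC provides a non-discrete extremally disconnected topological group. Such groups have been obtained from CH in [Si], from a selective ultrafilter in [L] and from $\mathfrak p=\mathfrak c$ in [M]. Conversely, a $P$-point has been derived from such a group under additional hypotheses: that its topology is maximal (Protasov, see [Z2]), or that it has a countable non-closed discrete subset [Z1]. The best result known to us is that of [R-S] (see also [H-vM]): a *countable* example yields a rapid ultrafilter, so consistently there is no countable example. As far as we know the uncountable case remained open, and so did the question whether every countable example yields a $P$-point.

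We use an almost disjoint family argument and a model from [F-S-Z], where $ccc$ $P$-sets in $\omega^*$ are excluded by confronting the chain condition with almost disjoint sets indexed by the branches of the binary tree. There those sets are generic; here they are produced by the group multiplication. Accordingly, we need only a chain condition at the identity of the group. It yields a closed $P$-set with $ccc$, which in the extremally disconnected case is a point. Two further ideas are borrowed. The counting in Sec.2 is modelled on the counting of gaps in [B-H], and the function $\varphi$ that makes the count continuous is a form of Peetre's $K$-functional [B-L].

&nbsp;

**Sec.1.** Let $G$ be a Hausdorff topological group, not necessarily abelian, with identity $e$. A neighbourhood always means a neighbourhood of $e$. A space is a *$P$-space* if its $G_\delta$ sets are open. It is an *$F'$-space* if disjoint cozero sets have disjoint closures. Extremally disconnected spaces, basically disconnected spaces and $F$-spaces are all $F'$-spaces.

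**Definition.** *A set $U\subseteq G$ is essential if $e\in\overline U$. The group $G$ has $ccc$ at $e$ if there is no uncountable family of essential cozero sets whose pairwise intersections are inessential.*

If $G$ is an $F'$-space, such a family cannot have even two members. Indeed, their traces on a small cozero neighbourhood would be disjoint essential cozero sets.

A *prenorm* is a continuous function $\rho:G\to[0,\infty)$ with $\rho(e)=0$, $\rho(x^{-1})=\rho(x)$ and $\rho(xy)\le\rho(x)+\rho(y)$. We use the Birkhoff–Kakutani lemma ([A-T], §3.3):

$$\text{for any neighbourhoods } V_N\ (N<\omega) \text{ there is a prenorm }\rho\text{ with }\{\rho<2^{-N}\}\subseteq V_N\text{ for all }N.\tag{1.1}$$

From now on $G$ has $ccc$ at $e$ and is not a $P$-space. By (1.1) we may fix a prenorm $\rho$ such that $\{\rho=0\}$ is not a neighbourhood.

We first find long gaps in the values of $\rho$ near $e$, by the almost disjoint family argument of [F-S-Z], (1.2). Choose $\delta_k>0$ so that each of the intervals
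$$R_k=(2^{-k-1}\delta_k,\ 2^{k+1}\delta_k)$$
lies to the right of the next one. For $Z\subseteq\omega$ let $R(Z)=\rho^{-1}[\bigcup_{k\in Z}R_k]$. This is a cozero set, it is inessential when $Z$ is finite, and $R(Z)\cap R(Z')=R(Z\cap Z')$. Applying $ccc$ to an uncountable almost disjoint family, we get an infinite $Z=\{k_0<k_1<\dots\}$ with $R(Z)$ inessential.

Put $\varepsilon_n=\delta_{k_n}$, so that $\varepsilon_{n+1}<\varepsilon_n/2$. Let $C$ be a cozero neighbourhood which misses $R(Z)$ and on which $\rho<\varepsilon_4$. Define
$$W_n=\{x\in G:\ \varepsilon_{n+1}<\rho(x)<\varepsilon_n\},\qquad \Omega=\{x\in C:\ \rho(x)>0\}.$$
Then $\Omega$ is an essential cozero set. Each $x\in\Omega$ lies in exactly one $W_n$, and we call this $n$ the *level* $\ell(x)$. We have
$$n\ge4\quad\text{and}\quad 2^{n+1}\varepsilon_{n+1}<\rho(x)<2^{-n}\varepsilon_n,\qquad\text{for }x\in\Omega,\ n=\ell(x).\tag{1.2}$$

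By a *$ccc$ ideal* we mean a proper ideal $I$ on $\omega$, containing the finite sets, such that $P(\omega)/I$ has $ccc$. Since the $W_n$ are disjoint cozero sets,
$$I_0=\Big\{A\subseteq\omega:\ \bigcup_{n\in A}W_n\text{ is inessential}\Big\}$$
is a $ccc$ ideal. It is maximal if $G$ is an $F'$-space.

For $X\notin I$ write $I|X=\{A:A\cap X\in I\}$. If $I$ is a $ccc$ ideal and $I|X$ is a $P$-ideal, then the filter dual to $I|X$ defines a non-empty closed $P$-set with $ccc$ in $\omega^*$. If moreover $I$ is maximal, this set is a $P$-point.

**Lemma 1.3.** *Let $I$ be a $ccc$ ideal such that no $I|X$ is a $P$-ideal. Then there is a map $\pi:\omega\to\omega$ whose fibres are in $I$ and such that every set on which $\pi$ is finite-to-one is in $I$.*

Proof. Call a set outside $I$ *good* if it carries a map with these two properties. We show that every $X\notin I$ has a good subset.

Partition $X$ into sets $D_k\in I$ such that no member of $I$ almost contains all of them. Let $\mathcal Y$ consist of the subsets of $X$ that meet each $D_k$ in a finite set. Then $X\setminus Y\notin I$ for all $Y\in\mathcal Y$. Take a maximal family in $\mathcal Y\setminus I$ with pairwise intersections in $I$. By $ccc$ it can be listed as $Y_0,Y_1,\dots$ The set
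$$Y=\bigcup_m\big(Y_m\setminus(D_0\cup\dots\cup D_m)\big)$$
belongs to $\mathcal Y$ and contains each $Y_m$ modulo $I$. By maximality, every member of $\mathcal Y$ disjoint from $Y$ is in $I$. So $X\setminus Y$ is good, as witnessed by the map with value $k$ on $D_k$.

It follows that $P(\omega)/I$ has a maximal antichain consisting of good sets $X_m$. It is countable, so we may take the $X_m$ disjoint. A set whose intersection with every $X_m$ is in $I$ is itself in $I$. Give the maps on the $X_m$ disjoint ranges, and let $\pi$ be their union, extended by one further value on $\omega\setminus\bigcup_mX_m$. QED

Aiming at a contradiction, we assume until Theorem 2.9 that
$$\begin{gathered}\text{either }\omega^*\text{ has no non-empty closed }P\text{-set with }ccc,\\ \text{or }G\text{ is an }F'\text{-space and }\omega^*\text{ has no }P\text{-point.}\end{gathered}\tag{1.4}$$

Then Lemma 1.3 can be applied repeatedly. Let $\pi_i$ be the map it gives for $I_i$, and put $I_{i+1}=\{A:\pi_i^{-1}[A]\in I_i\}$. This is again a $ccc$ ideal, and it is maximal if $I_i$ is.

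For a neighbourhood $B$ define
$$L_0(B)=\{n:\ B\cap W_n\ne\emptyset\},\qquad L_{i+1}(B)=\{t:\ L_i(B)\cap\pi_i^{-1}(t)\text{ is infinite}\}.$$
The map $\pi_i$ is finite-to-one on $L_i(B)\setminus\pi_i^{-1}[L_{i+1}(B)]$. By induction, $\omega\setminus L_i(B)\in I_i$ for all $i$. In particular
$$L_i(B)\neq\emptyset\quad\text{for every }i\text{ and every neighbourhood }B.\tag{1.5}$$

Let $f_0$ be the identity on $\omega$ and $f_{i+1}=\pi_i\circ f_i$. Put
$$j(n)=\min_i\max(i,f_i(n)),\qquad g_i(n)=\max(j(n),f_i(n)).$$
The fibres of every $f_i$ are in $I_0$, so $\{n:j(n)\le N\}\in I_0$ for each $N$. Thus there is a neighbourhood $V_N$ which misses all the $W_n$ with $j(n)\le N$. By (1.1) there is a second prenorm $\lambda$ such that
$$\lambda(x)\ge2^{-j(n)},\quad\text{for all }x\in W_n.\tag{1.6}$$

&nbsp;

**Sec.2.** We compare the two prenorms. For $z\in G$ and $N,k<\omega$ let
$$\varphi_z(N,k)=\min\Big(1,\ \inf\{2^N\lambda(b)+\rho(a)/\varepsilon_k:\ z=ba\}\Big).$$
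This is non-decreasing in $N$ and in $k$, and $\varphi_e=0$. Absorbing a left factor into $b$, or a right factor into $a$, we obtain
$$|\varphi_{yz}(N,k)-\varphi_z(N,k)|\le2^N\lambda(y),\qquad|\varphi_{zx}(N,k)-\varphi_z(N,k)|\le\rho(x)/\varepsilon_k.\tag{2.1}$$
In particular $\varphi_z(N,k)$ is continuous in $z$. For $x\in\Omega$ of level $n$ we have
$$\varphi_x(N,k)\le2^{-n}\ \text{ if }k\le n,\qquad\varphi_x(N,k)=1\ \text{ if }k>n\text{ and }N\ge j(n).\tag{2.2}$$

The first part follows from (1.2) and (2.1). If the second failed, we would have $x=ba$ with $\lambda(b)<2^{-j(n)}$ and $\rho(a)<\varepsilon_{n+1}$. Then $|\rho(b)-\rho(x)|<\varepsilon_{n+1}$, so $b\in W_n$ by (1.2). This contradicts (1.6).

Thus $\varphi_z$ resembles the characteristic function of the region above a staircase in the $(N,k)$-plane. We shall count the long steps of this staircase. Let $\psi:\mathbb R\to[0,1]$ be $0$ up to $1/3$, equal to $1$ from $2/3$ on, and linear in between. Define
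$$F_{i,k}(z)=\psi\big(\varphi_z(j(k),k+1)-\varphi_z(g_i(k),k)\big),\qquad\Phi_i(z)=\sum_{k<\omega}F_{i,k}(z).$$

**Lemma 2.3.** *Let $x\in\Omega$ have level $n$, let $J\ge j(n)$, and let $y\in G$ satisfy $\delta=2^J\lambda(y)\le1/10$. Then for every $i$ at most $2J$ of the numbers $F_{i,k}(yx)$, $k>n$, are non-zero, and*
$$\sum_{k>n}|F_{i,k}(yx)-F_{i,k}(x)|\le24J\delta.$$
*Consequently, on $\Omega$ the sum defining $\Phi_i$ has finitely many non-zero terms at each point, and $\Phi_i$ is continuous.*

Proof. Put $z=yx$. We claim that
$$|\varphi_z(N,k)-\varphi_x(N,k)|\le\delta,\quad\text{for all }N\text{ and all }k>n.\tag{2.4}$$
For $N\le J$ this is (2.1). For $N\ge J$ we have $\varphi_x(N,k)=1$ and $\varphi_z(N,k)\ge\varphi_z(J,k)\ge1-\delta$.

Suppose that $k>n$ and $F_{i,k}(z)>0$, and put $N=j(k)$. Since $g_i(k)\ge N$, we get
$$\varphi_z(N,k+1)-\varphi_z(N,k)>1/3.$$
This forces $N<J$, as otherwise $\varphi_z(N,k)\ge1-\delta$. For a fixed $N$ the displayed inequality holds for at most two values of $k$, by monotonicity. This proves the first assertion. Taking $y=e$, it holds for $x$ as well.

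So at most $4J$ terms of the sum in the lemma are non-zero. Each is at most $6\delta$, by (2.4) and because $\psi$ is $3$-Lipschitz.

The finitely many $F_{i,k}$ with $k\le n$ are continuous. Hence $\Phi_i(yx)\to\Phi_i(x)$ as $y\to e$. QED

The next lemma says that the staircase of a suitable product $yx$ is that of $y$ joined to that of $x$, and that the step at the junction may or may not be counted.

**Lemma 2.5.** *Let $x,y\in\Omega$, $n=\ell(x)>\ell(y)$ and $J\ge j(n)$. Suppose that $yx\in C$, that $2^J\lambda(y)\le1/10$, and that $F_{i,k}(y)=0$ for all $k\ge n$. Then $yx\in\Omega$, and*
$$|\Phi_i(yx)-\Phi_i(x)-\Phi_i(y)+\kappa|\le24J\,2^J\lambda(y)+6n2^{-n}$$
*holds in each of the following cases:*

(a) *$\kappa=0$ and $2^{g_i(n)}\lambda(y)\le1/10$;*

(b) *$\kappa=1$ and $g_i(n)\ge j(\ell(y))$.*

Proof. Put $z=yx$. Since $\rho(y)>\rho(x)$, we have $\rho(z)>0$, so $z\in\Omega$. By (1.2) and (2.1),
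$$|\varphi_z(N,k)-\varphi_y(N,k)|\le2^{-n},\quad\text{for all }N\text{ and all }k\le n.\tag{2.6}$$

For $k<n$ we have $F_{i,k}(x)=0$ by (2.2), and $|F_{i,k}(z)-F_{i,k}(y)|\le6\cdot2^{-n}$ by (2.6). For $k\ge n$ we have $F_{i,k}(y)=0$. The terms with $k>n$ are estimated in Lemma 2.3. Also $F_{i,n}(x)=1$ by (2.2). It remains to check that $F_{i,n}(z)=1-\kappa$.

In case (a), (2.2) and (2.4) give $\varphi_z(j(n),n+1)\ge9/10$. By (2.1) and (2.6), $\varphi_z(g_i(n),n)\le1/10+2^{-n}$. As $n\ge4$, the difference exceeds $2/3$, so $F_{i,n}(z)=1$.

In case (b), (2.2) applied to $y$ gives $\varphi_y(g_i(n),n)=1$. Hence $\varphi_z(g_i(n),n)\ge1-2^{-n}$ and $F_{i,n}(z)=0$. QED

For $r\ge2$ put $S_r=\sum_{0<i<r}\Phi_i$.

**Lemma 2.7.** *For every neighbourhood $B$ and every $r\ge2$ there are $z_0,\dots,z_{r-1}\in B\cap\Omega$ and a real $c$ such that, for each $s<r$, the number $S_r(z_s)$ is within $1/4$ of $c-s$ modulo $r$.*

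Proof. Take a neighbourhood $B_1$ with $B_1B_1\subseteq B\cap C$. Since $\Omega$ is essential and $\mathbb R/r\mathbb Z$ is compact, there is a real $c_0$ such that the set
$$Y=\{y\in B_1\cap\Omega:\ S_r(y)\text{ is within }1/8\text{ of }c_0\text{ modulo }r\}$$
has elements with arbitrarily small $\lambda(y)$.

By (1.5) pick $t_r\in L_r(B_1)$. Put $J=\max(r,t_r)$ and fix $0<\eta\le1/10$ with $24rJ\eta<1/16$. For $s=r-1,\dots,1,0$, in this order, choose first $y_s$ and then $t_s$ so that

1. $y_s\in Y$ and $2^M\lambda(y_s)\le\eta$, where $M=\max(J,t_{s+1},\dots,t_r)$;
2. $t_s\in L_s(B_1)$, $\pi_s(t_s)=t_{s+1}$, and $t_s\ge j(\ell(y_{s'}))$ whenever $s\le s'<r$.

As $t_{s+1}\in L_{s+1}(B_1)$, there are infinitely many choices for $t_s$. So we may take $n=t_0$ large enough that $6rn2^{-n}<1/16$, that $n>\ell(y_s)$ for all $s$, and that $F_{i,k}(y_s)=0$ for all $k\ge n$ and $i,s<r$.

Pick $x\in B_1\cap W_n$ and put $z_s=y_sx$. We have $f_i(n)=t_i$ for $i\le r$. Hence $j(n)\le J$ and $g_i(n)=\max(j(n),t_i)$.

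Apply Lemma 2.5 to $x$ and $y_s$. Case (a) holds for $s<i<r$, by 1. Case (b) holds for $0<i\le s$, by 2. Summing over $i$,
$$|S_r(z_s)-S_r(x)-S_r(y_s)+s|<1/8.$$
So $c=S_r(x)+c_0$ is as required. QED

To obtain almost disjoint sets we must be able to read the modulus $r$ from the point itself. One more multiplication achieves this.

For each $m$ take pairwise disjoint open arcs $T_\tau$, $\tau\in2^m$, of length $2^{-m}$ in $\mathbb R/\mathbb Z$. With $r=2^{m+2}$ define
$$O_\tau=\{z\in\Omega:\ 2^{-m-1}<\lambda(z)<2^{-m+1}\ \text{ and }\ S_r(z)/r\in T_\tau \pmod 1\}.$$
By Lemma 2.3, $O_\tau$ is a cozero subset of the cozero set $\Omega$. Hence it is a cozero set in $G$.

**Lemma 2.8.** *For every neighbourhood $B$ there is an $m$ such that $B$ meets $O_\tau$ for all $\tau\in2^m$.*

Proof. Take a neighbourhood $B_1\subseteq\{\lambda<1\}$ with $B_1B_1\subseteq B\cap C$. Pick $t\in L_1(B_1)$ and put $J=\max(1,t)$. There are $v_k\in B_1\cap\Omega$ whose levels $n_k$ tend to infinity and satisfy $\pi_0(n_k)=t$. Then $j(n_k)\le J$, and $\lambda(v_k)\ge2^{-J}$ by (1.6).

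Passing to a subsequence, we may assume that $\lambda(v_k)$ converges to some $\sigma\in(0,1]$. We may also assume that, for each $i$, the sequence $\langle g_i(n_k):k<\omega\rangle$ is eventually constant or tends to infinity.

Let $m$ satisfy $2^{-m}\le\sigma<2^{-m+1}$, and put $r=2^{m+2}$. Let $M\ge J$ bound the eventual values of the eventually constant sequences with $0<i<r$. Fix $0<\eta\le1/10$ such that
$$24rJ\eta<1/8\quad\text{and}\quad 2^{-m-1}<\sigma-2\eta<\sigma+2\eta<2^{-m+1}.$$
Let $z_0,\dots,z_{r-1}$ be given by Lemma 2.7 for the neighbourhood $B_1\cap\{2^M\lambda<\eta\}$.

For all large $k$, Lemma 2.5 applies with $x=v_k$ and $y=z_s$, for all $s<r$ and $0<i<r$. Case (a) holds if $g_i(n_k)$ is eventually constant, and case (b) holds otherwise. So the case does not depend on $s$.

Fix such a $k$ for which also $6rn_k2^{-n_k}<1/8$ and $|\lambda(v_k)-\sigma|<\eta$. The points $z_sv_k$ lie in $B\cap\Omega$, and $|\lambda(z_sv_k)-\sigma|<2\eta$. Moreover there is a real $c'$ such that, for each $s<r$, the number $S_r(z_sv_k)$ is within $1/2$ of $c'-s$ modulo $r$. Every open arc of length $4/r=2^{-m}$ therefore contains one of the points $S_r(z_sv_k)/r$. QED

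**2.9. Theorem.** *Let $G$ be a topological group which is not a $P$-space. If $G$ has $ccc$ at $e$, then $\omega^*$ contains a non-empty closed $P$-set with $ccc$. If $G$ is an $F'$-space, then $\omega^*$ contains a $P$-point.*

Proof. If either assertion fails for $G$, then $G$ has $ccc$ at $e$ and (1.4) holds, so all of the above applies. For a branch $\beta\in2^\omega$ and $p<2$ let
$$X^p_\beta=\bigcup_{m\equiv p\ (\mathrm{mod}\ 2)}O_{\beta\restriction m}.$$
These are cozero sets. By Lemma 2.8, $X^0_\beta\cup X^1_\beta$ is essential for every $\beta$. Hence there is a $p$ such that $X^p_\beta$ is essential for uncountably many $\beta$.

The intervals $(2^{-m-1},2^{-m+1})$ with $m$ of a fixed parity are pairwise disjoint. So are the sets $O_\tau$ with $\tau$ of a fixed length. If $\beta\restriction m\ne\beta'\restriction m$, it follows that
$$X^p_\beta\cap X^p_{\beta'}\subseteq\{z:\ \lambda(z)>2^{-m}\},$$
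which is inessential. This contradicts $ccc$ at $e$. QED

It remains to quote two known results. By a theorem of Isbell ([G-J], 12H), an extremally disconnected $P$-space of cardinality less than the first measurable cardinal is discrete. Hence, in ZFC, *a non-discrete extremally disconnected group yields a $P$-point or a measurable cardinal.*

By [F-S-Z], the constructible universe has a set-generic extension in which $\omega^*$ has no non-empty closed $P$-set with $ccc$. No such extension has a measurable cardinal. In this model, by Theorem 2.9, every topological group which is not a $P$-space fails $ccc$ at $e$. In particular, every basically disconnected group is a $P$-space there, and *every extremally disconnected group is discrete.*

For the last two conclusions any model with neither $P$-points nor measurable cardinals will do, such as Shelah's original one [W] or those of [C-G], built over $L$. The latter allow the continuum to be arbitrarily large. Together with the examples under CH, this shows that the existence of a non-discrete extremally disconnected group is independent of ZFC.

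&nbsp;
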